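\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The empirical measure of an arbitrary law]{The mean Wasserstein error of the empirical measure of an arbitrary law, up to an iterated logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

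\begin{abstract}
Consider $N$ independent points with law $\mu$ in a Polish space. For every $p>0$, we show that the mean transport cost of order $p$ between their empirical measure and $\mu$ equals the value of a deterministic network problem, up to a power of the iterated logarithm $\log^*N$. The only assumption is a finite moment of order $p$. For $p\le1$, the formula is expressed through effective resistances. We also prove that the error factor cannot be replaced by a constant. As applications, the Ajtai-Koml\'os-Tusn\'ady lower bound extends to two-dimensional laws on any metric space, and weakly dependent samples converge, law by law, as fast as independent ones, both up to a power of $\log^*N$.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Notation}
Let $(E,d)$ be a Polish space, let $p>0$, and let $\mu$ be a law on $E$ with a finite moment of order $p$. We write $\mu_N=N^{-1}\sum_1^N\delta_{X_i}$, where the $X_i$ are independent with law $\mu$, and
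$$
\cT_p(\mu,\nu)=\inf\{\E\, d(X,Y)^p \;:\; X\sim\mu,\ Y\sim\nu\}.
$$
In Euclidean space, Fournier-Guillin \cite{fg} bound $\E\cT_p(\mu_N,\mu)$ in terms of the dimension and of a moment of $\mu$. They point out that particular laws may converge much faster. Our goal is to find the rate of each individual law.

Put $L_0=1$, $L_{i+1}=2^{L_i}$ and $\log^*N=\min\{i\ge1: L_i\ge N\}$, so that $\log^*N\le5$ for $N\le2^{65536}$. The letters $c,C$ denote positive absolute constants, and $C_p$ depends only on $p$.

Let $\nu$ be a law with finite support $V$. An {\it edge} is a pair $e=\{x,y\}\subset V$, and $d_e=d(x,y)$. A {\it flow} is an antisymmetric function $J$ on $V\times V$, and $\dv J(x)=\sum_yJ(x,y)$. A {\it routing} of $\nu$ is a family of flows $\theta=(\theta^z)_{z\in V}$ with $\dv\theta^z=\delta_z-\nu$. Its {\it loads} and its {\it congestion} are
$$
\sigma_{\{x,y\}}=\big(\Var_{z\sim\nu}\theta^z(x,y)\big)^{1/2},\qquad
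\tau=\max_{x\in V}\frac{1}{\sqrt N\,\nu(x)}\sum_{e\ni x}\sigma_e .
$$
Subtracting $\sum_z\nu(z)\theta^z$ from each flow, we always assume that this mean vanishes. Finally, we set
$$
\Lambda_{p,N}(\mu)=\inf_{\nu,\theta}\Big\{\cT_p(\mu,\nu)+\frac{(1+\tau)^{(p-1)_+}}{\sqrt N}\sum_e\sigma_e\,d_e^p\Big\}.
$$
Here $\nu$ ranges over the finitely supported laws whose atoms have mass at least $1/N$, and $\theta$ over the routings of $\nu$.

\subsection{Two-sided moment estimates}
Here is our main result.

\begin{thm}\label{main}
For every $(E,d)$, $p>0$ and $\mu$ as above, and every $N\ge1$,
$$
\frac{\Lambda_{p,N}(\mu)}{C_p(\log^*N)^{4\max(p,1)}}\le\E\cT_p(\mu_N,\mu)\le C_p\,\Lambda_{p,N}(\mu).
$$
\end{thm}

Two facts, checked in Section \ref{sflow}, make $\Lambda_{p,N}$ easy to use. Consider conductances $c_e\ge0$ making $V$ connected. Let $R(x,y)$ be the effective resistance, and put
$$
T(c,\nu)=\frac12\sum_{x,y}\nu(x)\nu(y)R(x,y).
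$$
Then, for $p\le1$,
\begin{equation}\label{res}
\Lambda_{p,N}(\mu)=\inf_{\nu,c}\Big\{\cT_p(\mu,\nu)+\Big(\frac{T(c,\nu)}N\sum_ec_ed_e^{2p}\Big)^{1/2}\Big\}.
\end{equation}
Next, let $F:E\to\rr^r$ be $1$-Lipschitz, with a range of diameter at most $\Delta$, and let $S=\tr[(\Cov_\mu F)^{1/2}]$. Then
\begin{equation}\label{dual}
\Lambda_{1,N}(\mu)\ge\min\Big\{\frac S{2\sqrt N},\frac{S^2}{4r\Delta}\Big\}.
\end{equation}
An upper bound thus follows from any electrical network, and a lower bound from any Lipschitz map into a Euclidean space. For instance, the factor $\sqrt{\log N}$ of Ajtai-Koml\'os-Tusn\'ady \cite{akt} is the square root of the mean resistance of the planar grid.

One might take the iterated logarithm for an artefact of the proof. In fact an unbounded function of $\log^*N$ has to appear.

\begin{thm}\label{gap}
For every large $N$, there is a finitely supported law $\mu$ on a Euclidean space such that
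$$
0<\E\cT_1(\mu_N,\mu)\le\frac{C\,\Lambda_{1,N}(\mu)}{(\log\log^*N)^{1/3}}.
$$
\end{thm}

For $p=1$, the worst ratio therefore lies between $c(\log\log^*N)^{1/3}$ and $C(\log^*N)^4$. We do not know its exact order, nor whether it is bounded in a Euclidean space of fixed dimension.

The precision of Theorem \ref{main} is enough to identify logarithmic corrections.

\begin{cor}\label{ex}
(a) If every ball of radius $r$ has $\mu$-mass at most $r^2$, then for large $N$,
$$\E\cT_1(\mu_N,\mu)\ge c(\log^*N)^{-4}\sqrt{(\log N)/N}.$$

(b) Let $\mu$ be uniform on $[0,1]\times\{0,1\}^{\mathbb N}$, with the distance $|t-t'|+2^{-\min\{i:\omega_i\ne\omega'_i\}}$. Then $\Lambda_{1,N}(\mu)\asymp N^{-1/2}(\log N)^{3/4}$ for large $N$, although the balls have mass of order $r^2$, as in the square.
\end{cor}

It also gives a comparison in which $\Lambda_{p,N}$ does not appear.

\begin{cor}\label{dep}
Let $p\le2$ and $\kappa\ge1$. Let $Y_1,\dots,Y_N$ have law $\mu$ and satisfy $\Var\sum_if(Y_i)\le\kappa N\Var_\mu f$ for all bounded $f$. Then
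$$
\E\cT_p\Big(\frac1N\sum_i\delta_{Y_i},\mu\Big)\le C_p\big(\sqrt\kappa\,(\log^*N)^4\big)^{\max(p,1)}\,\E\cT_p(\mu_N,\mu).
$$
\end{cor}

This covers pairwise independent samples, stationary reversible chains with a spectral gap, and the $\rho$-mixing sequences of \cite{fg}.

\subsection{Linear flows}
Behind Theorem \ref{main} lies a statement with no metric in it. For $\nu$ with finite support $V$ and independent standard Gaussian variables $g_z$, consider the centered white noise
$$
\xi=\sum_{z\in V}g_z\sqrt{\nu(z)}\,(\delta_z-\nu).
$$
For lengths $\ell_e>0$, put $\|\xi\|_\ell=\min\{\sum_e\ell_e|J_e|:\dv J=\xi\}$.

\begin{thm}\label{lin}
Let $n=|V|$. Assume that the numbers $b_e\ge0$ satisfy $\E\|\xi\|_\ell\le\sum_e\ell_eb_e$ for all $\ell$. This holds if $b_e=\E|J_e|$ for some random flow with $\dv J=\xi$. Then $\nu$ has a routing such that $\sigma_e\le C(\log^*n)^4\,b_e$ for every edge $e$.
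\end{thm}

In other words, any way of transporting white noise can be replaced by a linear one, at almost the same price on every edge.

\subsection{Comments}
The known bounds for general laws mostly come from chaining or from nested partitions, see Dudley \cite{du}, Dereich-Scheutzow-Schottstedt \cite{dss}, Boissard-Le Gouic \cite{blg}, Fournier-Guillin \cite{fg} and Weed-Bach \cite{wb}. They add up the contributions of all scales, which already loses a factor $\sqrt{\log N}$ on the square. Sharp results have relied on a specific geometry. We refer to Bobkov-Ledoux \cite{bl} for the line, to \cite{akt} and Talagrand \cite{t} for the square, and to Armegioiu-Goldman-Grotto-Trevisan \cite{aggt} for the exact constants on the two-dimensional torus.

The closest earlier work is due to Boedihardjo \cite{bo}. For an arbitrary law, he characterizes $\E\cT_1(\mu_N,\mu)$ through quantization errors, up to a power of $\log N$, and obtains partial results for $p>1$.

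That the optimal flow should be nearly linear in the data is the ansatz of Caracciolo-Lucibello-Parisi-Sicuro \cite{clps}, justified on surfaces by Ambrosio-Stra-Trevisan \cite{ast}. Theorems \ref{gap} and \ref{lin} say to what extent it holds in general. In computer science, linear flows are called oblivious routings, see e.g. \cite{ghrss}.

Our proof borrows several ideas. Adding random bumps until the slope becomes too large goes back to \cite{akt}. We extract the bumps from a spectral embedding, as in Lee-Oveis Gharan-Trevisan \cite{lot}, and we use the series law of Nash-Williams, see \cite{lp}. The principle that slow growth leaves room for few harmonic functions is found in Colding-Minicozzi \cite{cm}, Kleiner \cite{k} and Hino \cite{h}. The new point is a rank reduction which works on any network, without doubling or Poincar\'e inequality. The proof of Theorem \ref{gap} combines the usual bending of Laakso-type graphs, see \cite{lap}, with the double-or-nothing martingale.

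\subsection{Plan of the paper}
Section \ref{sflow} contains the upper bound. In Section \ref{sred}, the lower bound and Theorem \ref{lin} are reduced to Proposition \ref{core}. This proposition is prepared in Sections \ref{sbump} and \ref{smat} and proved in Section \ref{score}. Theorem \ref{gap} is proved in Section \ref{sgap} and the corollaries in Section \ref{sex}.

\section{Flows and couplings}\label{sflow}

We first turn a flow into a coupling.

\begin{lem}\label{coup}
Let $\nu$ have finite support $V$, let $\alpha$ be a law on $V$, and let $\dv J=\alpha-\nu$. With $t(x)=1+\sum_y|J(x,y)|/\nu(x)$,
$$
\cT_p(\alpha,\nu)\le C_p\sum_{x,y}|J(x,y)|\,d(x,y)^p\,t(x)^{(p-1)_+}.
$$
\end{lem}

\begin{proof}
Decompose $J$, without cancellations, into cycles and weighted simple paths from $(\alpha-\nu)_+$ to $(\alpha-\nu)_-$, and discard the cycles. If $p\le1$, it suffices to couple the two ends of each path.

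Let $p>1$. On a path $x_0,\dots,x_k$, mark both ends, and mark each other vertex independently with probability $w_i=1/t(x_i)$. For consecutive marks $x_a,x_b$, H\"older's inequality gives
$$
d(x_a,x_b)^p\le\sum_{a\le i<b}d(x_i,x_{i+1})^p\,w_i^{1-p}\,\Sigma_i^{p-1},\qquad \Sigma_i:=\sum_{a\le i'<b}w_{i'} .
$$
On either side of the $i$-th step, the run of unmarked vertices has total weight above $s$ with probability at most $e^{-s}$. Hence $\E\Sigma_i^{p-1}\le C_p$.

Coupling consecutive marks and averaging, we get a plan from $(\alpha-\nu)_++\gamma$ to $(\alpha-\nu)_-+\gamma$ with the announced cost. The definition of $t$ ensures that $\gamma\le\nu$. Adding $\alpha\wedge\nu+\nu-\gamma$ on the diagonal, we obtain the required bound for $\cT_p(\beta,\nu)$, where $\beta=(\alpha+\nu)/2$. Since $\cT_p(\alpha,\beta)\le\cT_p(\alpha,\nu)/2$, the triangle inequality gives $(1-2^{-1/p})^p\,\cT_p(\alpha,\nu)\le\cT_p(\beta,\nu)$.
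\end{proof}

Sampling from an optimal coupling of two laws $\mu,\nu$ shows that
\begin{equation}\label{stab}
\E\cT_p(\mu_N,\mu)\le C_p\big(\cT_p(\mu,\nu)+\E\cT_p(\nu_N,\nu)\big).
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Fix $\nu,\theta$, and let the $Z_i$ be independent with law $\nu$. The flow $J=N^{-1}\sum_i\theta^{Z_i}$ has divergence $\nu_N-\nu$. Since $\nu(z)\ge1/N$, we have $|\theta^z_e|\le\sqrt N\sigma_e$. Rosenthal's inequality (or the variance alone if $p\le2$) thus gives $\|J_e\|_{L^{p\vee1}}\le C_p\sigma_e/\sqrt N$, whence $\|t(x)\|_{L^{p\vee1}}\le C_p(1+\tau)$. We conclude by Lemma \ref{coup}, H\"older's inequality and \eqref{stab}.
\end{proof}

\begin{proof}[Proof of \eqref{res} and \eqref{dual}]
We have $\sigma_e^2=\frac12\sum_{z,z'}\nu(z)\nu(z')(\theta_e^z-\theta_e^{z'})^2$, and $\theta^z-\theta^{z'}$ is a unit flow from $z$ to $z'$. By Thomson's principle, $\sum_e\sigma_e^2/c_e\ge T(c,\nu)$, with equality for the electrical routing. Hence, for all lengths $\ell_e>0$,
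\begin{equation}\label{thom}
\min_\theta\sum_e\ell_e\sigma_e=\inf_c\Big(T(c,\nu)\sum_ec_e\ell_e^2\Big)^{1/2}.
\end{equation}
Indeed, use the Cauchy-Schwarz inequality in one direction and $c_e=\sigma_e/\ell_e$ in the other. This proves \eqref{res}.

The number $S_\nu=\tr[(\Cov_\nu F)^{1/2}]$ is the nuclear norm of the operator from $L^2(\nu)$ to $\rr^r$ with kernel
$$F(z)-\nu(F)=\sum_{\{x,y\}}\theta^z(x,y)(F(x)-F(y)).$$
This is a sum of operators of rank one, so $S_\nu\le\sum_e\sigma_ed_e$. Realize the operators for $\mu$ and $\nu$ on an optimal coupling. Their difference has Hilbert-Schmidt norm at most $(\Delta\cT_1(\mu,\nu))^{1/2}$, so that $|S-S_\nu|^2\le r\Delta\cT_1(\mu,\nu)$. Thus either $S_\nu\ge S/2$ or $\cT_1(\mu,\nu)\ge S^2/(4r\Delta)$.
\end{proof}

\section{Reduction to networks}\label{sred}

Fix a set $V$ with $n\ge2$ points, a law $\nu$ of full support and conductances making $V$ connected. Put $T=T(c,\nu)$. Let $\cX$ be the metric graph in which each edge with $c_e>0$ is an interval of length $1/c_e$. Integrals over $\cX$ are with respect to length, and $\cE(f)=\int|f'|^2$. Recall that $|f(x)-f(y)|^2\le R(x,y)\cE(f)$ for $x,y\in V$. We write $\langle f,\xi\rangle=\sum_{x\in V}f(x)\xi(x)$.

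\begin{prop}\label{core}
There are a deterministic nonzero $u\in L^2(\cX)$ and a random Lipschitz function $f$, defined jointly with $\xi$, such that $|f'|\le u$ a.e. and
$$
\E\langle f,\xi\rangle\ge c\,(\log^*n)^{-4}\sqrt T\,\|u\|_{L^2}.
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{lin}]
We may assume $n\ge2$. Fix $\ell$, let $J$ be an optimal flow for $\|\xi\|_\ell$, and put $c_e=\E|J_e|/\ell_e$. This network is connected, and $A:=\E\|\xi\|_\ell=\sum_ec_e\ell_e^2$. With $f,u$ as in Proposition \ref{core},
$$
\E\langle f,\xi\rangle\le\sum_ec_e\ell_e\int_eu\le\sum_e\sqrt{c_e}\,\ell_e\|u\|_{L^2(e)}\le\sqrt A\,\|u\|_{L^2}.
$$
Hence $\sqrt T\le\Theta\sqrt A$ with $\Theta=C(\log^*n)^4$. By \eqref{thom}, $\min_\theta\sum_e\ell_e\sigma_e\le\Theta A\le\Theta\sum_e\ell_eb_e$. The vectors which dominate the loads of some routing form a closed convex set. As $\ell$ is arbitrary, no hyperplane separates $\Theta b$ from this set.
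\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Choose a realization $\nu=N^{-1}\sum_i\delta_{x_i}$ of $\mu_N$ with $\cT_p(\mu,\nu)\le\E\cT_p(\mu_N,\mu)$. Its white noise has the law of $N^{-1/2}\sum_ig_i(\delta_{x_i}-\nu)$.

Let $P_i,P_i'$ be independent Poisson$(1)$ variables. Then $\PP(|g_i|>t)\le C\,\PP(|P_i-P_i'|>t)$ for all $t$. For symmetric variables, such a domination implies $\E\|\sum g_iv_i\|\le C\,\E\|\sum(P_i-P_i')v_i\|$ in any normed space \cite[Lemma 4.6]{lt}. The sequence $h(m)=m\E\|\nu_m-\nu\|_\ell$ is nondecreasing and subadditive, so $h(m)\le(1+m/N)h(N)$. Therefore
$$
\E\|\xi\|_\ell\le CN^{-1/2}\,\E h\Big(\sum_iP_i\Big)\le C\sqrt N\,\E\|\nu_N-\nu\|_\ell .
$$

Let $\pi$ be an optimal plan for $\cT_p(\nu_N,\nu)$, and let $b_{\{x,y\}}=\E[\pi(x,y)+\pi(y,x)]$. Then $\E\|\nu_N-\nu\|_\ell\le\sum_e\ell_eb_e$ for every $\ell$. Theorem \ref{lin} gives a routing with $\sigma_e\le C(\log^*N)^4\sqrt N\,b_e$. Moreover $\sum_{e\ni x}b_e\le2\nu(x)$ and $\sum_eb_ed_e^p=\E\cT_p(\nu_N,\nu)$. Thus
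$$
\Lambda_{p,N}(\mu)\le\cT_p(\mu,\nu)+C_p(\log^*N)^{4\max(p,1)}\,\E\cT_p(\nu_N,\nu).
$$
It remains to apply \eqref{stab} with $\mu$ and $\nu$ exchanged.
\end{proof}

\section{Resistance and bumps}\label{sbump}

A bounded Borel function $\ell\ge0$ on $\cX$ defines a pseudo-distance, namely the infimum of $\int_\gamma\ell$ over the paths $\gamma$ joining two points. We first show that the corresponding balls cannot be too light.

\begin{lem}\label{series}
Let $0<a_{j+1}\le a_j/16$ and let $\ell_j\ge0$ be bounded, for $j$ in a finite range. Let $m_j(x)$ be the $\nu$-mass of the open $\ell_j$-ball with center $x$ and radius $a_j$. Then
$$
\sum_{x\in V}\nu(x)\sum_{j:\,m_j(x)\le1/2}\frac{a_j}{\sqrt{m_j(x)}}\le10\Big(T\sum_j\int\ell_j^2\Big)^{1/2}.
$$
\end{lem}

\begin{proof}
Replace $\ell_j$ by $\max_{i\le j}2^{i-j}\ell_i$. This increases the left side and multiplies $\sum_j\int\ell_j^2$ by at most $4/3$. Call $\rho_j$ the new pseudo-distances, and put $g_{j,x}=\min\{1,(2-4\rho_j(x,\cdot)/a_j)_+\}$.

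Since $\{g_{j+1,x}>0\}\subset\{g_{j,x}=1\}$, the derivatives of these functions have disjoint supports for fixed $x$. The sum of the $g_{j,x}/\cE(g_{j,x})$ over the $j$ with $m_j(x)\le1/2$ vanishes on a set of mass at least $1/2$. For $y$ in this set, we get $R(x,y)\ge\sum_j1/\cE(g_{j,x})$. Hence
$$
\sum_x\nu(x)\sum_{j:\,m_j(x)\le1/2}\frac1{\cE(g_{j,x})}\le4T.
$$
On the other hand,
$$
\sum_x\nu(x)\frac{a_j^2\,\cE(g_{j,x})}{m_j(x)}\le16\int\ell_j^2(y)\sum_{x:\,\rho_j(x,y)<a_j/2}\frac{\nu(x)}{m_j(x)}\,dy\le16\int\ell_j^2 .
$$
We conclude by the Cauchy-Schwarz inequality.
\end{proof}

Let $\varphi_1,\dots,\varphi_{n-1}$ be the nonconstant eigenfunctions of the network, orthonormal in $L^2(\nu)$ and affine on the edges. We write $\cE(\varphi_i)=1/t_i$, with $t_1\ge t_2\ge\dots$. Since $R(x,y)=\sum_it_i(\varphi_i(x)-\varphi_i(y))^2$, we have $T=\sum_it_i$.

\begin{lem}\label{bumps}
Assume $T\ge256\,t_1$, and let $q\ge8$ be an integer. There are $K\le4n^2$, heights $a_1,\dots,a_K$ with $0<a_{j+1}\le2^{-q}a_j$, and disjoint finite index sets $\cB_1,\dots,\cB_K$ with the following properties. Each $B\in\cB_j$ carries a Lipschitz function $\psi_B:\cX\to[0,a_j]$, equal to $a_j$ on a nonempty set $V_B\subset V$. With $s_B=a_j\sqrt{\nu(V_B)}$,

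(i) $\nu(\psi_B>0)\le\min\{1/2,\,2^{14}\nu(V_B)\}$;

(ii) for $B\ne B'$, the sets $\{\psi_B>0\}$ and $\{\psi_{B'}>0\}$ are disjoint if $B,B'$ lie in the same $\cB_j$, or if $s_B,s_{B'}$ lie in the same interval $[2^i,2^{i+1})$;

(iii) $\sum_B\cE(\psi_B)\le CT$ and $\sum_Bs_B\ge cT/q$.
\end{lem}

\begin{proof}
{\bf Step 1.} For $k\in\zz$, let $\Phi_k$ be the vector of the functions $t_i\varphi_i$ with $2^{-k-1}<t_i\le2^{-k}$. Then
$$
\sum_k\cE(\Phi_k)=T,\qquad\sum_k2^k\nu(|\Phi_k|^2)\ge T/2,\qquad\nu(\langle\Phi_k,v\rangle^2)\le4^{-k}|v|^2 .
$$
For $j\in\zz$, define $\ell_j\ge0$ by
$$
\ell_j^2=\sup_{i\le j}2^{i-j}\sum_k|\Phi_k'|^2\,\one_{\{2^{-i-1}<|\Phi_k|<2^{2-i}\}},
$$
so that $\sum_j\int\ell_j^2\le6T$. Let $\rho_j$ be the associated pseudo-distance, and put $B_j(x,r)=\{\rho_j(x,\cdot)\le r2^{-j}\}$. We have $B_{j+i}(x,r)\subset B_j(x,2^{-i/2}r)$ for $i\ge0$. Set
$$
m_j(x)=\nu(B_j(x,1/4)),\qquad w_j(x)=2^{-j}m_j(x)^{-1/2}\,\one_{\{m_j(x)\le1/2\}}.
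$$
For $x\in V$, the sum $\sum_jw_j(x)$ is finite, since $\ell_j=0$ for very negative $j$.

Suppose that $2^{-j}\le|\Phi_k(x)|<2^{1-j}$. On $B_j(x,1/4)$ we have $|\Phi_k-\Phi_k(x)|\le2^{-j}/4$. Chebyshev's inequality in the direction $\Phi_k(x)$ then gives $m_j(x)\le4^{j+1-k}$. If $k\ge j+2$, it follows that $2^k|\Phi_k(x)|^2\le2^k4^{1-j}\le8w_j(x)$. Summing a geometric series, the $k$ of this type which share the same $j$ contribute at most $16w_j(x)$. If $k\le j+1$, then $2^k|\Phi_k(x)|^2\le2^{4-k}$, and all such $k$ contribute at most $64t_1$. Consequently $\sum_j\nu(w_j)\ge T/64$.

\step{Step 2.} Call $x\in V$ {\it good for} $j$ if $m_j(x)\le1/2$ and $m_{j+6}(x)\ge2^{-14}m_j(x)$. If $x$ is not good for $j$, then $w_j(x)\le w_{j+6}(x)/2$. The good pairs thus carry at least half of $\sum_j\nu(w_j)$.

For each $j$, choose a maximal set of good points at mutual $\rho_j$-distance greater than $2^{-j}/8$. To each chosen point $x$, associate an index $B$ with
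$$
V_B=V\cap B_j(x,1/32),\qquad\psi_B=\min\{2^{-j},(2^{1-j}-32\rho_j(x,\cdot))_+\}.
$$
Since $\nu(V_B)\ge m_{j+6}(x)\ge2^{-14}m_j(x)$, property (i) holds. For fixed $j$ the sets $\{\psi_B>0\}$ are disjoint, so $\sum_B\cE(\psi_B)\le CT$. The balls $B_j(x,1/8)$ cover the good points, and $m_j\ge\nu(B_j(x,1/8))$ on such a ball. The integral of $w_j$ over it is thus at most $2^{-j}m_j(x)^{1/2}\le2^7s_B$. Hence $\sum_Bs_B\ge cT$.

\step{Step 3.} Keep only the best residue class of $j$ modulo $q$. Suppose that $\psi_B\psi_{B'}\not\equiv0$, where $B$ has center $x$ and level $j$, and $B'$ has level $j'\ge j+q$. Then $V_{B'}\subset B_j(x,1/4)$, so $s_{B'}\le2^{7-q}s_B\le s_B/2$. This proves (ii).

In particular, each dyadic interval contains at most $n$ of the $s_B$. Discarding the $B$ with $s_B<\max_{B'}s_{B'}/(8n)$ loses at most half of the sum and leaves at most $4n^2$ indices. We finally renumber the levels that remain.
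\end{proof}

\section{A matrix inequality}\label{smat}

The iterated logarithm enters through the next lemma. We write $\lambda_1\ge\lambda_2\ge\dots$ for eigenvalues and $\|\cdot\|$ for the operator norm.

\begin{lem}\label{mat}
Let $i_*\ge1$ and $D\ge\max(i_*,4)$. There is a function $\phi\ge0$ of the eigenvalues of a positive semidefinite $D\times D$ matrix with the following properties.

(a) It is concave and homogeneous of degree one in the matrix. It is nondecreasing, and $2D^2$-Lipschitz for the $\ell^1$ norm, in the ordered eigenvalues.

(b) Let $(M_A)$ be a random finite family of positive semidefinite matrices such that $M=\E\sum_AM_A$ satisfies $\lambda_1(M)<L_{i_*}\lambda_D(M)$. Then
$$
\E\sum_A\|M^{-1/2}M_AM^{-1/2}\|\le4i_*+\frac{4D^2}{\lambda_D(M)}\Big(\phi(M)-\E\sum_A\phi(M_A)\Big).
$$
\end{lem}

\begin{proof}
For $0\le i<i_*$ and $1\le l\le D$, put $\beta_i=\log(4DL_{i+1})$ and
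$$
f_i(u)=\min\Big\{1,\frac{\log(1+u)}{\beta_i}\Big\},\quad G_i(t,\Gamma)=t\tr f_i(\Gamma/t),\quad\tau_l(\Gamma)=\frac1D\sum_{k\ge l}\lambda_k(\Gamma),
$$
with $G_i(0,\Gamma)=0$. The functions $G_i$ and $\tau_l$ are concave and homogeneous. Moreover $0\le\partial_tG_i\le D$ and $0\le f_i'\le1$. Hence $\phi(\Gamma)=\sum_{i,l}G_i(\tau_l(\Gamma),\Gamma)$ satisfies (a).

We turn to (b). Put $\Delta=\phi(M)-\E\sum_A\phi(M_A)$ and $\lambda_k=\lambda_k(M)$. By concavity and homogeneity, each term of $\phi$ contributes a nonnegative amount to $\Delta$.

Let $\vartheta_A$ be the top eigenvalue of $M^{-1/2}M_AM^{-1/2}$, with unit eigenvector $v_A$. Set
$$M_A'=M_A-\tfrac12\vartheta_A(M^{1/2}v_A)^{\otimes2}.$$
Then $M_A-M_A'$ has rank at most one and is dominated by $M_A'$. Thus $\det(t+M_A)\le2\det(t+M_A')$ for $t>0$, so that
\begin{equation}\label{rk1}
G_i(t,M_A)\le G_i(t,M_A')+t/\beta_i .
\end{equation}
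In an eigenbasis of $M$, the matrix $M'=\E\sum_AM_A'$ has diagonal entries $(1-\delta_k)\lambda_k$, where $0\le\delta_k\le1/2$ and $\sum_k\delta_k=\frac12\E\sum_A\vartheta_A$.

The sets $I_i=\{k:L_i\le\lambda_k/\lambda_D<L_{i+1}\}$, $i<i_*$, partition $\{1,\dots,D\}$. Fix a nonempty one, and put $l=\max I_i$ and $t=\tau_l(M)$. For $k\in I_i$ we have $1\le\lambda_k/t\le DL_{i+1}$, whence
$$f_i(\lambda_k/t)-f_i((1-\delta_k)\lambda_k/t)\ge\delta_k/(2\beta_i).$$
By \eqref{rk1}, concavity, and the inequality $\tr f_i(X)\le\sum_kf_i(X_{kk})$,
$$
\E\sum_AG_i(\tau_l(M_A),M_A)\le G_i(t,M')+\frac t{\beta_i}\le G_i(t,M)+\frac t{\beta_i}\Big(1-\frac12\sum_{k\in I_i}\delta_k\Big).
$$
Therefore $\sum_{I_i}\delta_k\le2+2\beta_i\Delta/t$. Finally, $t\ge L_i\lambda_D/D$ and $\beta_i\le\log(4D)+L_i\le DL_i$, so that $\beta_i/t\le D^2/\lambda_D$. We sum over $i$.
\end{proof}

We apply $\phi$ to any positive semidefinite matrix of rank at most $D$, through its $D$ largest eigenvalues, completed by zeros if needed.

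\section{Construction of the test function}\label{score}

The natural candidate for Proposition \ref{core} is $\sum_B\pm\psi_B$, where a bump is omitted when the earlier ones already have a large slope on its support. Omissions are rare if the earlier derivatives span few dimensions there. We shall deform the bumps so that they span at most $D\asymp\log^*n$ dimensions.

\begin{proof}[Proof of Proposition \ref{core}]
If $T<256t_1$, take $f=\operatorname{sign}\langle\varphi_1,\xi\rangle\,\varphi_1$ and $u=|\varphi_1'|$. Otherwise, let $i_*$ be the least integer with $L_{i_*}>8n^2$, and put
$$
D=\max\{384\,i_*,D_0\},\qquad q=\lceil4\log_2D\rceil,\qquad\pi=c_0D^{-5}.
$$
The absolute constants $D_0$ (large) and $c_0$ (small) are fixed in Steps 5 and 6. We use the bumps of Lemma \ref{bumps} and the function $\phi$ of Lemma \ref{mat}.

\step{Step 1: walls and rooms.} The construction is random and has $K$ stages. All choices are made measurably. At each moment we have a finite set of points of $\cX$, called {\it walls}, and a Lipschitz map $F$ from $\cX$ to a Euclidean space. The components of the complement of the walls are called {\it rooms}. For open $A\subset\cX$, put $\Gamma_A=\int_AF'\otimes F'$. After each stage, the following will hold:
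\begin{equation}\label{ind}
\text{on each room $A$, the map $F$ is harmonic and $\Gamma_A$ has rank at most $D$.}
\end{equation}
Harmonic means that $\int F'\varphi'=0$ for each Lipschitz $\varphi$ vanishing outside $A$. Initially there are no walls, and $F$ has no coordinates.

Stage $j$ also produces a function $w_j\ge0$, initially equal to $a_j$. To {\it cut} an open set $O$ along a Lipschitz function $\varphi$, we draw a new uniform variable $\omega\in(0,1)$. We declare as walls the points of $O$ where $\varphi\in\omega+\zz$, and on $O$ we replace $w_j$ by $\min\{w_j,a_j\operatorname{dist}(\varphi,\omega+\zz)\}$.

By the area formula, a cut a.s. creates finitely many walls, none of them in $V$. The boundary of $O$ will always consist of walls of the current stage. Thus $w_j$ remains Lipschitz and vanishes on these walls, and the cut adds at most $a_j^2\int_O|\varphi'|^2$ to $\cE(w_j)$. Each point will take part in at most $D+4$ cuts per stage, so that
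\begin{equation}\label{thin}
\PP(w_j(x)<ta_j)\le2(D+4)t\qquad\text{for all }x\in\cX,\ t>0.
\end{equation}

\step{Step 2: cells and their coordinates.} We describe stage $j$. Write $a=a_j$, and let $\E_j$ be the expectation given the earlier stages. Put
$$
b=b_j=\min\Big\{\sum_{B\in\cB_j}\psi_B,\ \min_{i<j}2^{-q(j-i)/2}w_i\Big\}.
$$
A {\it core vertex} is a point $x\in V_B$, with $B\in\cB_j$, such that $b(x)=a$. A {\it cell} is a component $Q$ of $\{b>0\}$ containing a core vertex. It lies in a single room and in a single set $\{\psi_B>0\}$, and we write $B=B(Q)$. Let $\chi=b/a$ on the cells and $\chi=0$ elsewhere. Put
$$
\kappa_Q=\int_Q|b'|^2,\qquad\iota_Q=K^{-1}\tr\Gamma_Q,\qquad\cV_Q=\text{range of }\Gamma_Q .
$$

Consider a Lipschitz map $z$ from $Q$ to a $D$-dimensional Euclidean space, and let $\bar\nu$ be the image of $\nu(\cdot\,|\,Q)$ under $z$. For $v$ in this space, let $\varrho(v)$ be the least $r\ge a$ such that the closed ball $\bar B(v,r)$ has $\bar\nu$-mass at least $D^{-3}$. The function $\varrho$ is $1$-Lipschitz. Define
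$$
r_y(v)=\big(\varrho(y)^2+|v-y|^2\big)^{1/2},\qquad U_k(v)=\int r_y(v)^{-2k}\,\bar\nu(dy),
$$
$$
\eta(v)=\frac{a^2U_3(v)}{U_2(v)},\qquad S(v)=\frac{a^2}{U_2(v)}\int\frac{(v-y)^{\otimes2}}{r_y(v)^8}\,\bar\nu(dy).
$$
Clearly $\tr S\le\eta\le1$. We have $r_y(v)^2\le5\varrho(v)^2$ for $y\in\bar B(v,\varrho(v))$, and $U_2\le U_3^{2/3}$. Hence
\begin{equation}\label{eta}
\eta\ge a^2U_3^{1/3}\ge\frac{a^2}{5D\varrho^2}.
\end{equation}
Also, $r_y$ is $1$-Lipschitz and $r_y\ge\varrho/\sqrt2$. If $|v-v_0|\le\delta\varrho(v_0)$, then $r_y(v)/r_y(v_0)=1+O(\delta)$, and the vector $(v-y)/r_y(v)$ differs by $O(\delta)$ from its value at $v_0$. We may thus fix an absolute $\delta>0$ such that
\begin{equation}\label{slow}
|v-v_0|\le\delta\varrho(v_0)\ \Longrightarrow\ \eta(v_0)\le2\eta(v)\ \text{ and }\ \|S(v)-S(v_0)\|\le\eta(v)/24 .
\end{equation}

We now choose $z$. If $\dim\cV_Q<D$, we take $z=0$ and put $e=0$. Otherwise we say that $Q$ is {\it full}. For a matrix $0\preceq\Gamma\preceq\Gamma_Q$ on $\cV_Q$, we then consider
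$$
W=(\lambda_D(\Gamma)+\iota_Q)(\Gamma+\iota_Q)^{-1},\qquad z=W^{1/2}(F-F(x_Q)),
$$
where $x_Q$ is a fixed point of $Q$. The map $\Gamma\mapsto\int_Q\chi^2\eta(z)F'\otimes F'$ is continuous and preserves the compact convex set $\{0\preceq\Gamma\preceq\Gamma_Q\}$. By Brouwer's theorem, we can choose $\Gamma$ such that
\begin{equation}\label{fix}
\Gamma=\int_Q\chi^2\eta(z)\,F'\otimes F'.
\end{equation}
Let $e\in\cV_Q$ be a unit vector with $We=e$. In both cases $|\langle F',e\rangle|\le|z'|$, and we set
$$
H_Q=\int_Q\chi^2\eta(z)|z'|^2 .
$$

\step{Step 3: the update.} We perform the following cuts, in this order.
\begin{enumerate}
\item Cut $\cX$ along $\chi^2$, and call $\omega_1$ the variable used.
\item Cut each $Q\cap\{\chi^2>\omega_1\}$ along $\log\varrho(z)$.
\item Cut each resulting room $O\subset Q\cap\{\chi^2>\omega_1\}$ along each of the $D$ coordinates of $\sqrt D\,z/(\delta\inf_O\varrho(z))$.
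\item Cut $\cX$ along the function $\beta_0$ equal to $(5\min\{\chi,2-\varrho(z)/a\}-1)_+$ on the cells and to $0$ elsewhere. With $\omega_4$ the variable used, put $\beta=(\beta_0-\omega_4)_+$ and $O_Q=Q\cap\{\beta>0\}$.
\item Cut each $O_Q$ along $\langle F,e\rangle/a$. With $\omega_5$ the variable used, put $\zeta=\langle F,e\rangle/a-\omega_5-\upsilon$, where $\upsilon$ is independent and uniform on $\{0,1,2,3\}$.
\end{enumerate}
We have $\PP(\omega_1<\chi^2)=\chi^2$ given the past. By \eqref{eta}, $\chi^2\eta(z)\ge c/D$ on $\{\beta_0>0\}$. Using \eqref{eta} for the second and third cuts as well, we find
\begin{equation}\label{wen}
\E_j\cE(w_j)\le C\sum_Q(\kappa_Q+D^2H_Q).
\end{equation}

Independently, we declare the stage and its cells {\it active} with probability $\pi$. Let $h_1,h_2$ be $4$-periodic and affine between integers, with respective values $0,1,2,3$ and $0,1,1,0$ at the points $0,1,2,3$. On each active cell $Q$, we replace $F$ by
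$$F-a\min\{h_1(\zeta),3\beta\}\,e,$$
and we append the new coordinate
$$
F^Q=a\min\{h_2(\zeta),(\beta-1)_+\}\,\one_Q .
$$

On a new room, $\beta$ and $\zeta$ cross no integer, so either $F^Q$ vanishes, or $\beta>1$ and $\zeta\in(0,3)$ modulo $4$. In the second case, the modified $\langle F,e\rangle$ is constant. Hence the rank is still at most $D$ on each room. The change takes place in $O_Q$ and only affects $\langle F,e\rangle$ and $F^Q$. The energy $I_Q$ of these two new functions on $O_Q$ satisfies
\begin{equation}\label{inj}
I_Q\le C(\kappa_Q+DH_Q).
\end{equation}

Finally, we replace $F$ on each room by the harmonic map with the same values on the walls. This decreases each $\Gamma_A$ in the order of matrices, and \eqref{ind} holds again. The stage is over.

Let $I$ be the sum of the $I_Q$ over the active cells of all stages. Then $\cE(F)\le I$ at all times, so the sum of all the $\iota_Q$ is at most $I$. We also note a {\it persistence property}: if $\langle F,v\rangle$ is constant on a room at some moment, it keeps that value there forever. Indeed, $v$ is orthogonal to $\cV_Q$, hence to $e$, for any later cell $Q$ in this room, and harmonic replacement preserves constants.

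\step{Step 4: a Hardy inequality.} In this step, $F$ is the map at the beginning of stage $j$, and $A$ ranges over the new rooms. Put $\eta_A=\inf_A\eta(z)$ if $A\subset Q\cap\{\chi^2>\omega_1\}$ for some full cell $Q$, and $\eta_A=0$ otherwise. Set $M_A=\eta_A\Gamma_A$ and
$$
M_Q=\E_j\sum_{A\subset Q}M_A,\qquad\Delta_Q=\phi(M_Q)-\E_j\sum_{A\subset Q}\phi(M_A)\ge0 .
$$
We claim that
\begin{equation}\label{hardy}
H_Q\le\kappa_Q+384D^2\Delta_Q+2D\iota_Q .
\end{equation}
We may assume that $Q$ is full. Put $\lambda=\lambda_D(\Gamma)$. By \eqref{fix}, $H_Q=\tr(W\Gamma)$, which lies between $D\lambda$ and $D(\lambda+\iota_Q)$. We may thus also assume that $\lambda\ge\iota_Q$.

The map $z$ is harmonic on $Q$. We test it against $\chi^2X(z)$, where $X=-\nabla\log U_2$, as in the classical ground state argument. Since $\nabla X=-\nabla^2U_2/U_2+X\otimes X$, we get
$$
-\int_Q\chi^2\frac{\langle z',\nabla^2U_2(z)z'\rangle}{U_2(z)}=-\int_Q\big(\chi^2\langle X(z),z'\rangle^2+2\chi\chi'\langle X(z),z'\rangle\big)\le\int_Q|\chi'|^2 .
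$$
As $-a^2\nabla^2U_2/U_2=4\eta\,\mathrm{Id}-24S$, this reads
$$4H_Q\le\kappa_Q+24\int_Q\chi^2\langle z',S(z)z'\rangle.$$

The last integral is the $\E_j$-mean of the integral of $\langle z',S(z)z'\rangle$ over $Q\cap\{\chi^2>\omega_1\}$. By the third cut, \eqref{slow} applies to any two values of $z$ on a room $A$ of this set. Freezing $S$ at one point of $A$ and using $\tr S\le\eta$, we get
$$
\int_A\langle z',S(z)z'\rangle\le\frac1{24}\int_A\eta(z)|z'|^2+2\|W^{1/2}M_AW^{1/2}\| .
$$
Therefore
$$3H_Q\le\kappa_Q+48\,\E_j\sum_{A\subset Q}\|W^{1/2}M_AW^{1/2}\|.$$

By \eqref{slow} and \eqref{fix}, $M_Q\preceq\Gamma\preceq2M_Q$. It follows that $W\preceq2\lambda M_Q^{-1}$, that $\lambda_D(M_Q)\ge\lambda/2$, and that $\lambda_1(M_Q)\le K\iota_Q\le2K\lambda_D(M_Q)$. Lemma \ref{mat}(b) applies and gives
$$
3H_Q\le\kappa_Q+384\,i_*\lambda+768D^2\Delta_Q .
$$
Since $384\,i_*\lambda\le D\lambda\le H_Q$, the claim follows.

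\step{Step 5: the energy budget.} Let $\Phi_j$ be the sum of the $\phi(\Gamma_A)$ over the rooms at the end of stage $j$. Consider a room $A_0$ at the beginning of this stage. With the notation of Step 4,
$$\Gamma_{A_0}=\sum_{Q\subset A_0}M_Q+\E_j\sum_{A\subset A_0}(1-\eta_A)\Gamma_A.$$
All these matrices live on one space of dimension at most $D$. Concavity and homogeneity thus give
$$
\phi(\Gamma_{A_0})\ge\sum_{Q\subset A_0}\Delta_Q+\E_j\sum_{A\subset A_0}\phi(\Gamma_A).
$$

Next, the nonzero eigenvalues of $\Gamma_A$ are those of the operator $\sum_kF_k'\otimes F_k'$ on $L^2(A)$, where the $F_k$ are the coordinates of $F$ in any orthonormal basis. Removing a coordinate lowers them. Adding one raises them by a total equal to its energy. The update of an active cell therefore raises $\sum_A\phi(\Gamma_A)$ by at most $2D^2I_Q$, while harmonic replacement lowers this sum. Since $\Phi_0=0\le\Phi_K$, we obtain $\E\sum_Q\Delta_Q\le2D^2\E I$, the sum being over all stages.

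Put $\mathsf k=\E\sum_j\cE(b_j)$ and $\mathsf h=\E\sum_QH_Q$. Both are finite, by induction on the stages, because $H_Q\le\tr\Gamma_Q$. By \eqref{inj} and \eqref{hardy},
$$
\E I\le C\pi(\mathsf k+D\mathsf h),\qquad\mathsf h\le\mathsf k+CD^4\,\E I\le\mathsf k+Cc_0(\mathsf k+\mathsf h).
$$
We fix $c_0$ so small that $\mathsf h\le3\mathsf k$. The definition of $b_j$, Lemma \ref{bumps}(iii) and \eqref{wen} then give $\mathsf k\le CT+C2^{-q}D^2\mathsf k$. As $2^{-q}\le D^{-4}$, we conclude that for $D_0$ large,
\begin{equation}\label{budget}
\mathsf k+\mathsf h\le CT,\qquad\E I\le C\pi DT .
\end{equation}

\step{Step 6: the new bumps keep enough mass.} Give each pair $(B,x)$ with $x\in V_B$ the weight $s_B\nu(x)/\nu(V_B)$. The total weight is $\Sigma=\sum_Bs_B\ge cT/q$. By \eqref{thin}, the probability that $x$ is not a core vertex at the stage of $B$ is at most $2(D+4)\sum_{i\ge1}2^{-qi/2}\le C/D$.

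Call a core vertex {\it tight} if $\varrho(z(x))=a$. To control the others, put
$$
\ell_j=2|b'|+\frac{2a|z'|}{\varrho(z)}\one_{\{\chi>1/2\}}
$$
on the cells of stage $j$, and $\ell_j=0$ elsewhere. By \eqref{eta} and \eqref{budget}, $\E\sum_j\int\ell_j^2\le CDT$.

A path of $\ell_j$-length less than $a$ starting from a core vertex $x\in Q$ stays in $Q\cap\{\chi>1/2\}$. Along it, $\int|z'|/\varrho(z)<1/2<\log2$. As $\varrho$ is $1$-Lipschitz, $z$ stays in the open ball with center $z(x)$ and radius $\varrho(z(x))$. If $x$ is not tight, this ball has $\bar\nu$-mass at most $D^{-3}$. In the notation of Lemma \ref{series}, we then have
$$m_j(x)\le D^{-3}\nu(Q)\le CD^{-3}\nu(V_B).$$
By that lemma, the core vertices which are not tight have mean total weight at most $CD^{-3/2}(T\cdot DT)^{1/2}=CT/D$.

For $D_0$ large, the tight vertices thus have mean total weight at least $\Sigma/2$. Tightness is decided before the cuts of the stage, and $\beta>3$ at a tight vertex $x$. With conditional probability $\pi/4$, the stage is active and $\zeta(x)\in(1,2)$ modulo $4$. In that case $F^Q=a$ on the room of $x$, and by persistence $F^Q(x)=a$ forever.

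Let $\alpha_B\nu(V_B)$ be the mass of the vertices of $V_B$ for which this happens, and put $\cG=\sum_B\alpha_Bs_B$. We have shown that $\E\cG\ge c\pi T/q$. In view of \eqref{budget}, some outcome of the construction satisfies
\begin{equation}\label{gain}
\cG\ge\frac cq\Big(\pi T+\frac ID\Big)\ge\frac cq\sqrt{\frac{\pi TI}D}.
\end{equation}
We fix such an outcome. From now on, $F=(F^Q)_Q$ is the final map, indexed by the active cells.

\step{Step 7: random signs.} For an active cell $Q$, let the superscript $<$ select the coordinates created at earlier stages. Up to walls, $O_Q$ and its complement are unions of rooms of the stage of $Q$. By persistence, $F^Q=0$ outside $O_Q$, and $(F^<)'\in\cV_Q$ a.e. on $O_Q$. Moreover, $\cV_Q$ only involves the coordinates $Q'$ with $Q\subset O_{Q'}$, and there is at most one of these per stage.

Let the $g_B$ be independent standard Gaussian variables, and let $\Pi_Q$ be the orthogonal projection on $\cV_Q$. Define, stage by stage,
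$$
\gamma_Q=\operatorname{sign}(g_{B(Q)})\,\one_{\{|\Pi_Q\gamma^<|^2\le2D\}},\qquad f=\sum_Q\gamma_QF^Q .
$$
The $\gamma_{Q'}$ of distinct stages are orthogonal, so $\E|\Pi_Q\gamma^<|^2\le\tr\Pi_Q\le D$. Thus $p_Q=\PP(\gamma_Q\ne0)\ge1/2$.

For a.e. $x$, consider the last $Q$ with $x\in O_Q$ and $\gamma_Q\ne0$. If there is none, then $f'(x)=0$. Otherwise
$$f'(x)=\langle(F^<)'(x),\Pi_Q\gamma^<\rangle+\gamma_Q(F^Q)'(x).$$
Hence $|f'|\le u:=\sqrt{3D}\,|F'|$, and $\|u\|_{L^2}^2\le3DI$.

\step{Step 8: conclusion.} By symmetry in each $g_B$,
$$
\Xi_B:=\E[g_Bf]=\sqrt{2/\pi}\sum_{Q:\,B(Q)=B}p_QF^Q .
$$
This function vanishes outside $\{\psi_B>0\}$, and $\|\Xi_B\|_{L^2(\nu)}\ge t_B:=s_B\sqrt{\alpha_B}/3$. Let $\Xi$ be the operator sending the basis vector of index $B$ to $\Xi_B-\nu(\Xi_B)\in L^2(\nu)$. The density of $\xi$ with respect to $\nu$ is a standard Gaussian vector in the space of centered functions. Coupling it with $(g_B)$ along the singular vectors of $\Xi$, we get $\E\langle f,\xi\rangle=\|\Xi\|_1$, the nuclear norm.

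Let $n(t)$ be the number of singular values of $\Xi$ which are at least $t$. Let $n_i(t)$ be the number of $B$ with $s_B\in[2^i,2^{i+1})$ and $t_B\ge t$. The corresponding $\Xi_B$ have disjoint supports, each of mass at most $1/2$. If $n_i(t)\ge1$, this gives $n(t/2)\ge\max\{n_i(t)-1,1\}\ge n_i(t)/2$. Since $n_i(t)=0$ unless $2^i>t$, we have $\sum_it2^{-i}n_i(t)\le4n(t/2)$. Integrating in $t$, we obtain
$$\frac{\cG}{18}=\sum_B\frac{t_B^2}{2s_B}\le8\|\Xi\|_1.$$
In particular $u\ne0$. By \eqref{gain},
$$
\E\langle f,\xi\rangle\ge\frac{c\sqrt\pi}{qD}\sqrt T\,\|u\|_{L^2}\ge cD^{-4}\sqrt T\,\|u\|_{L^2},
$$
and $D\le C\log^*n$.
\end{proof}

\section{The factor cannot be removed}\label{sgap}

\begin{proof}[Proof of Theorem \ref{gap}]
The notation is local to this section. Let $\|\cdot\|$ be the Kantorovich norm on signed measures of total mass zero, so that $\cT_1(\mu,\nu)=\|\mu-\nu\|$. Fix an integer $M\ge3$ and independent random signs $\e_k$. We view $\rr^k$ as the span of $e_1,\dots,e_k$.

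A {\it design of order $D$} consists of weights $w_k\ge0$, of points $x_k=c_k+a_ke_k$ with $a_k>0$ and $c_k\in\rr^{k-1}$, for $1\le k\le m$, and of a random measure
$$
\zeta=\sum_k\e_k(w_kN_k\delta_{x_k}-\rho_k).
$$
Here $N_k\ge0$, and $\rho_k$ is a finitely supported positive measure on $\rr^{k-1}$ with mass $w_kN_k$. Both are functions of $\e_1,\dots,\e_{k-1}$. We require that $S=\sum_kw_ka_k>0$ and
$$
\E N_k=D,\qquad\Var N_k\le2^MD,\qquad\E\|\zeta\|\le13DS/\sqrt M .
$$
Scaling the weights, we normalize $\sum_kw_k=1$. Let $R$ be the largest norm of a point involved, so that $S\le R$. The {\it size} of the design is $\max\{M,m,R/S\}$. There is a design of order $0$ with $m=w_1=a_1=1$.

\step{Step 1: raising the order.} Given a design of order $D$, we build one of order $D+1$, whose value of $S$ we call $S'$.

A {\it wire} is an oriented segment $[y,y']$ with a weight $b$, a type $t\le M$ and an intensity $Y$. The intensity is a product of $t$ factors $1\pm\e$ with independent signs $\e$. The {\it volume} of the wire is $b|y-y'|$. It equals the mean norm of its {\it boundary} $bY(\delta_{y'}-\delta_y)$.

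We start with the point $e_1$, of weight zero, and with the wire $[0,e_1]$, of weight $1$ and type $0$. Put $s=S/(2\sqrt MR^2)$. To {\it bend} a wire of type $t<M$, with length $2L$, midpoint $o$ and direction $u$, we open $m$ new coordinates with new signs. We place in them a copy of the given design, with points $o+sLx_k$ and weights $2bw_k$. We then replace the wire by $m$ paths, the $k$-th of which has weight $bw_k$ and vertices
$$
y,\quad y_k^-,\quad o+sLx_k,\quad y_k^+,\quad y',\qquad\text{where }y_k^\pm=o+sL(c_k\pm\sqrt Ma_ku).
$$
The two outer segments have type $t$ and intensity $Y$. The two inner ones have type $t+1$ and intensities $Y(1+\e_k)$ and $Y(1-\e_k)$, in this order. The sum of all the boundaries changes by
\begin{equation}\label{bd}
\sum_k\e_k\,bw_kY\big(2\delta_{o+sLx_k}-\delta_{y_k^-}-\delta_{y_k^+}\big).
\end{equation}

If the wire has volume $v$, the bending adds $g=sSv$ to $S'$. The inner segments have total volume $g\sqrt{M+1}$. Since $s\sqrt Ma_k\le1/2$, the outer ones have total volume
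$$
v\sum_kw_k\sqrt{(1-s\sqrt Ma_k)^2+s^2|c_k|^2}\le v-g\sqrt M+\frac g{2\sqrt M}.
$$
The total volume thus increases by an amount in $[0,g/\sqrt M]$. The sum of volume times type increases by at most $3g\sqrt M$.

As long as $S'\le\sqrt M/6$, the wires of type less than $M$ therefore have volume at least $1/2$, and bending all of them adds at least $sS/2$ to $S'$. After at most $r=\lceil MR^2/S^2\rceil$ such rounds, $S'>\sqrt M/6$, and we stop.

Let $\zeta'$ be the sum of all the terms \eqref{bd} and of all the copies of $\zeta$. It has the required form, with $N_k+Y$ in place of $N_k$. Here $Y$ is independent of $N_k$, has mean $1$ and has variance at most $2^M$. The terms \eqref{bd} add up to the final boundary minus the initial one, so
$$
\E\|\zeta'\|\le2+S'/\sqrt M+13DS'/\sqrt M\le13(D+1)S'/\sqrt M .
$$

There are at most $(4m)^r$ bendings, all wires have length and weight at most $1$, and all points have norm at most $r+1$. A design of size $h$ thus gives one of size at most $\exp(h^C)$. We obtain a design of order $D=M2^M$ and size at most $L_{CD}$.

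\step{Step 2: passing to white noise.} For this design, put
$$
\tilde\zeta=\frac\zeta D+\sum_k\e_kw_k\Big(1-\frac{N_k}D\Big)(\delta_{x_k}-\delta_{c_k})=\sum_k\e_k(w_k\delta_{x_k}-\tilde\rho_k).
$$
Since $\E|1-N_k/D|\le M^{-1/2}$, we have $\E\|\tilde\zeta\|\le14S/\sqrt M$. The signed measure $\tilde\rho_k$ lives on $\rr^{k-1}$, depends only on the earlier signs, and has mean total variation at most $2w_k$.

Let $P=\lceil4MR^2/S^2\rceil$. To each word $v$ of length $k\in\{1,\dots,m\}$ in $P$ letters, attach a new basis vector $e_v$ and an independent sign $\e_v$. Let $j_v$ be the isometry sending $e_i$ to $e_{v|i}$ for $i\le k$, where $v|i$ is the prefix of length $i$. Put $x_v=j_vx_k$, $c_v=j_vc_k$ and $w_v=w_kP^{-k}$.

For each word of length $m$, evaluate $\tilde\zeta$ at the signs of its prefixes and push it forward by its isometry. Then average over these words. The terms $\e_kw_k\delta_{x_k}$ produce $\sum_vw_v\e_v\delta_{x_v}$. Each copy of $\tilde\rho_k$ is multiplied by an average of $P$ signs independent of it. Hence
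$$
\E\Big\|\sum_vw_v\e_v(\delta_{x_v}-\delta_0)\Big\|\le\frac{14S}{\sqrt M}+\frac{2R}{\sqrt P}\le\frac{15S}{\sqrt M}.
$$

Now replace the signs by standard Gaussian variables $g_v$, and split these at the level $\sqrt{\log M}$. The contraction principle handles the bounded parts. We move the remaining parts from $x_v$ to $c_v$, at mean cost at most $S/\sqrt M$. We then move them to $0$, at mean cost at most $R/\sqrt P$, because $P$ words share each $c_v$. The Gaussian sum thus has mean norm at most $CS\sqrt{(\log M)/M}$.

Let $W^2=\sum_vw_v^2\le1/P$ and $\mu=W^{-2}\sum_vw_v^2\delta_{x_v}$. Replacing $\delta_0$ by $\mu$ costs at most $RW\le S/(2\sqrt M)$ in mean. The white noise $\xi$ of $\mu$ therefore satisfies $\E\|\xi\|\le CM^{-1/3}S/W$.

Let $\bar x$ be the mean of $\mu$, and let $S_\mu$ be the trace of the square root of its covariance. Then $WS_\mu$ is the nuclear norm of the matrix with columns $w_v(x_v-\bar x)$. It is at least $\sum_vw_v\langle x_v,e_v\rangle-RW\ge S/2$. Thus
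$$\E\|\xi\|\le CM^{-1/3}S_\mu.$$

\step{Step 3: finite samples.} The dimension and the number of atoms are at most $n=P^{m+1}$. We use the following theorem of Zhai \cite{z}. For $N$ centered i.i.d. vectors of $\rr^n$ bounded by $\beta$, the normalized sum is within quadratic Wasserstein distance $5\sqrt n\,\beta(1+\log N)/\sqrt N$ of the Gaussian law with the same covariance. Applied to the vectors $\delta_{X_i}-\mu$, it gives
$$
\sqrt N\,\E\cT_1(\mu_N,\mu)\le\E\|\xi\|+CRn(1+\log N)/\sqrt N .
$$
We also apply \eqref{dual} to the projection on the convex hull of the atoms. For $N\ge C(nMR/S)^4$, we get
$$\E\cT_1(\mu_N,\mu)\le CM^{-1/3}S_\mu/\sqrt N\le CM^{-1/3}\Lambda_{1,N}(\mu).$$
The condition on $N$ holds as soon as $\log^*N\ge CM2^M$. For large $N$, we may therefore take $M=\lfloor\frac12\log_2\log^*N\rfloor$.
\end{proof}

\section{Examples and dependent samples}\label{sex}

\begin{proof}[Proof of Corollary \ref{ex}]
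(a) In \eqref{res}, we may assume that $\cT_1(\mu,\nu)\le N^{-1/3}$. A ball of radius $r\ge N^{-1/9}$ then has $\nu$-mass at most $4r^2+N^{-1/3}/r\le5r^2$. Apply Lemma \ref{series} with $a_j=16^{-j}$ for $1\le j\le J=\lfloor\frac19\log_{16}N\rfloor$, and with $\ell_j=c_ed_e$ on the edge $e$. The associated distance dominates $d$ on $V$, so that
$$J/\sqrt5\le10\Big(TJ\sum_ec_ed_e^2\Big)^{1/2}.$$
Hence $T\sum_ec_ed_e^2\ge J/500$, and Theorem \ref{main} concludes.

(b) Let $J=\lfloor\log_4N\rfloor$, and let $\nu$ be uniform on $\{i2^{-J}:0\le i<2^J\}\times\{0,1\}^J$, the words being completed by zeros. Then $\cT_1(\mu,\nu)\le CN^{-1/2}$. Give conductance $1$ to the edges between neighbours in $t$, and conductance $4^{j-J}/J$ to the edges which flip the $j$-th digit. Then $\sum_ec_ed_e^2\le2$. The eigenfunctions are products of discrete cosines and Walsh functions, and
$$
T\le C+C\sum_{j=1}^J2^j\sum_{k\ge0}\frac1{k^2+4^j/J}\le CJ^{3/2}.
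$$
The upper bound follows from \eqref{res}.

For the lower bound, let $F$ have the coordinates $J^{1/4}4^{-j}\cos(\pi kt)\,w(\omega)$. Here $j\le J/4$, $1\le k\le2^j/\sqrt J$, and $w$ is a Walsh function whose last digit is the $j$-th. The block of index $j$ has norm at most $2^{-j}$, is $\pi J^{-1/2}$-Lipschitz in $t$, and depends only on the first $j$ digits of $\omega$. So $F$ is $C$-Lipschitz. It has at most $2N^{1/4}$ coordinates, which are centered and orthogonal, and their standard deviations add up to at least $cJ^{3/4}$. We conclude by \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dep}]
Fix $\nu,\theta$. Given the $Y_i$, draw the $Z_i$ independently from the kernel of an optimal coupling of $\mu$ and $\nu$. By the conditional variance formula, $\Var\sum_if(Z_i)\le\kappa N\Var_\nu f$. The flow $J=N^{-1}\sum_i\theta^{Z_i}$ thus satisfies $\|J_e\|_{L^2}\le\sigma_e\sqrt{\kappa/N}$. For $p\le2$, the argument of Section \ref{sflow} uses nothing more. It bounds the mean cost by $C_p\kappa^{\max(p,1)/2}\Lambda_{p,N}(\mu)$, and the lower bound of Theorem \ref{main} completes the proof.
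\end{proof}

\end{document}
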